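\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\cS}{\mathcal S}
\newcommand{\FF}{\mathfrak F}
\newcommand{\Ball}{\operatorname{Ball}}

\begin{document}

\title[Real positivity and approximation properties]{Real positivity and approximation properties of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable Banach space with the bounded approximation property which has the metric approximation property in no equivalent norm. It has the $\pi$-property, but it fails the commuting bounded approximation property, and so has no finite dimensional decomposition. The obstruction comes from the roots and support idempotents of real positive elements, as studied by Blecher and Ozawa. We also show that the infimum of the approximation constants of a space over its equivalent norms can be any number in $[1,\infty)$.
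\end{abstract}

\maketitle

\section{Introduction}

An {\em approximating net} for a Banach space $X$ is a bounded net of finite rank operators on $X$ which converges strongly to the identity. If there is one then $X$ has the {\em bounded approximation property} (BAP). One speaks of the $\lambda$-BAP if the operators can be chosen of norm at most $\lambda$, and of the {\em metric approximation property} (MAP) if $\lambda = 1$. If they can be chosen to commute then $X$ has the {\em commuting bounded approximation property} (CBAP), and if they can be chosen to be projections then $X$ has the {\em $\pi$-property}. A space with a finite dimensional Schauder decomposition (FDD) has both of the last two properties.

Most of the relations between these notions have long been understood. Figiel and Johnson \cite{FJ} showed that the BAP does not imply the MAP, by renorming a space with a basis. Szarek \cite{Szarek} found a space with an FDD and no basis, and Read found a separable space with the CBAP and no FDD (see \cite{Cas}). We are concerned with two questions which grew out of the work of Johnson, Rosenthal and Zippin in the early 1970s \cite{J1,JRZ,J3}. They are discussed in \cite{CK} and in Casazza's survey \cite{Cas}, and as far as we know they have remained open.
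\begin{itemize}
\item[(A)] Does every Banach space with the BAP have the MAP in some equivalent norm?
\item[(B)] Does every separable Banach space with the $\pi$-property have an FDD?
\end{itemize}
Johnson \cite{J3} proved that a separable space with the CBAP can be renormed to have the MAP, and Casazza and Kalton \cite{CK} proved the converse. So for separable spaces (A) asks whether the BAP implies the CBAP. By Grothendieck's theorem the answer is yes for reflexive spaces and for separable dual spaces. As for (B), the answer is yes if the projections are contractive \cite{J1}, or if $X^*$ has the BAP \cite{JRZ}. More generally, Casazza showed that a separable space has an FDD iff it has both the $\pi$-property and the CBAP (see \cite{Cas}).

We answer both questions in the negative, over the real and over the complex field. Theorem \ref{main1} gives a space with separable bidual and the $\pi$-property which can be renormed to have the $(1+\epsilon)$-BAP for each $\epsilon > 0$, but which cannot be renormed to have the MAP, fails the CBAP, and has no FDD. Nor can (A) be rescued by replacing $1$ with a larger universal constant. Write
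$$\beta(X) = \inf \{ \lambda : X \text{ has the $\lambda$-BAP in some equivalent norm} \} .$$
Theorem \ref{main2} gives, for every $K > 1$, a separable space with $\beta(X) = K$.

Our starting point is the work of Blecher and Ozawa \cite{BO} on real positivity in Banach algebras, which extends that of Blecher and Read \cite{BR}. A guiding principle there is that an element $x$ with $\Vert 1 - x \Vert \leq 1$ behaves like a positive element of a $C^*$-algebra: its roots $x^{1/n}$ stay bounded, and in the limit they produce a support idempotent. This is why separable right ideals with a real positive left bounded approximate identity have a commuting one \cite[Corollary 4.5]{BO}. We use the principle as an obstruction. An approximating net for $X$ leaves behind an operator $\phi$ on $X^{**}/X$, and if the net is contractive in some equivalent norm then $1 - \phi$ is real positive. We build $X$ so that operators on $X^{**}/X$ have `symbols' which are Lipschitz functions on $[0,1]$, and so that the symbol of $1-\phi$ is forced to equal $1$ at one end of the interval and $0$ at the other. The support idempotent would then disconnect the interval. Limits of approximating sequences in the bidual were used earlier by Godefroy and Kalton \cite{GK}, to prove positive results about commuting approximation.

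The paper is arranged as follows. Section 2 contains the support idempotent argument, and a renorming lemma which bounds $\beta(X)$ from above. In Section 3 we find a sequence of pairwise incomparable subspaces of the Gowers--Maurey space, one of which fails the approximation property while the others have bases. In Section 4 these are assembled into a reflexive space $V$ whose operators have symbols. In Section 5 we use a theorem of Lindenstrauss to realize $V$ as $X^{**}/X$, for a space $X$ with the BAP, and we compute the boundary values of the symbol of $\phi$. The answers to (A) and (B) are read off in Section 6.

We turn to notation and some standard facts. Scalars may be real or complex. Subspaces are closed, operators are bounded and linear, and $\Ball(X)$ is the closed unit ball. The identity of a unital Banach algebra has norm $1$. An operator between Banach spaces will be called {\em boundedly approximable} if it is the strong limit of a bounded net of finite rank operators. By convexity it is enough to have convergence in the weak operator topology. These operators form an operator ideal, which contains every operator that factors through a space with a basis.

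The {\em point-weak* topology} on $B(X^{**})$ is that of pointwise weak* convergence; closed balls are compact in it. By the principle of local reflexivity, each finite rank contraction on $X^{**}$ is a point-weak* limit of operators $T^{**}$, with $T$ a finite rank contraction on $X$. (Use Goldstine's theorem and the identity $(E \check{\otimes} Y)^{**} = E \check{\otimes} Y^{**}$ for finite dimensional $E$, first with $Y = X^*$ and then with $Y = X$.) Strictly singular operators form an operator ideal, and adding one to a Fredholm (resp.\ upper semi-Fredholm) operator gives an operator of the same kind \cite[Section 2.c]{LT1}.

The next lemma is a form of Grothendieck's argument that reflexive spaces with the approximation property have the MAP. Its point is that no common bound on the finite rank operators is assumed.

\begin{lemma} \label{groth}
Let $U$ be reflexive, and let $T \in B(U)$ be the strong limit of a sequence of operators, each of which is the strong limit of a sequence of finite rank operators on $U$. Then $T$ is boundedly approximable.
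\end{lemma}

\begin{proof}
Let $\omega$ be a weak operator continuous functional on $B(U)$ with $|\omega| \leq 1$ on the finite rank contractions. The set $\Delta = \Ball(U) \times \Ball(U^*)$ is compact in the product of the weak topologies, and the finite rank operators embed isometrically in $C(\Delta)$. Hence there is a measure $\mu$ on $\Delta$, of norm at most $1$, with
$$\omega(S) = \int_\Delta \langle Su, u^* \rangle \, d\mu(u,u^*)$$
for all $S$ of finite rank. By uniform boundedness and dominated convergence, the set of $S \in B(U)$ for which the integrand is Borel and this formula holds is closed under strong limits of sequences. So it contains $T$, and $|\omega(T)| \leq \Vert T \Vert$. By the bipolar theorem, $T$ is in the weak operator closure of the finite rank operators of norm at most $\Vert T \Vert$.
\end{proof}

\section{Support idempotents and approximating nets}

For a unital Banach algebra $A$ put $\FF_A = \{ x \in A : \Vert 1 - x \Vert \leq 1 \}$. If $x \in \FF_A$ and $0 < t < 1$ then the series
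\begin{equation} \label{root}
x^t = \sum_{k=0}^\infty \binom{t}{k} (-1)^k (1-x)^k
\end{equation}
converges absolutely, and $x^t \in \FF_A$. Indeed the coefficients with $k \geq 1$ are negative and have sum $-1$. This is \cite[Proposition 3.3]{BO}, where it is credited to Esterle, and it holds over either field. The support idempotent of $x$ is defined in \cite[Section 3]{BO} as a generalized weak* limit of $(x^{1/n})$ in $A^{**}$. We will take the limit after mapping into a function algebra.

By a {\em symbol algebra} we mean a unital Banach algebra $\cS$ of continuous scalar functions on $[0,1]$, under the pointwise operations, which contains the constants and the function $\zeta(t) = t$, and whose closed unit ball is compact in $C[0,1]$. We set $r(\zeta) = \lim_k \Vert \zeta^k \Vert^{1/k}$, which is at least $1$.

\begin{example} \label{lip}
The Lipschitz functions on $[0,1]$, with norm $\Vert f \Vert_\infty + {\rm Lip}(f)$, form a symbol algebra by the Arzel\`a--Ascoli theorem. Here $\Vert \zeta^k \Vert = k+1$, so that $r(\zeta) = 1$.
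\end{example}

\begin{example} \label{hinf}
Let $K > 1$. Consider the bounded holomorphic functions on the disk $\{ |z| < K \}$, with the supremum norm over that disk. For real scalars keep only those which are real on the real axis. Such functions are determined by their restrictions to $[0,1]$, and they form a symbol algebra by Montel's theorem. Here $r(\zeta) = K$.
\end{example}

\begin{lemma} \label{supp}
Let $\Gamma$ be a bounded unital homomorphism from a unital Banach algebra $A$ into a symbol algebra $\cS$. If $x \in \FF_A$ then $\Gamma(x)$ vanishes either everywhere or nowhere on $[0,1]$.
\end{lemma}

\begin{proof}
Let $g = \Gamma(x)$. Characters are contractive, so $|1 - g(t)| \leq 1$ for all $t$. By (\ref{root}), $\Gamma(x^{1/n})(t)$ is the principal root $g(t)^{1/n}$. Thus $\Gamma(x^{1/n})$ converges pointwise to the characteristic function of $\{ t : g(t) \neq 0 \}$. On the other hand $x^{1/n} \in \FF_A$, so these functions have norm at most $2 \Vert \Gamma \Vert$ in $\cS$, and a subsequence converges uniformly. The characteristic function is therefore continuous, hence constant.
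\end{proof}

Let $(T_\alpha)$ be an approximating net for $X$, and let $\Phi$ be a point-weak* limit point of $(T_\alpha^{**})$. Then $\Phi x = x$ for $x \in X$, so $\Phi$ induces an operator $\phi$ on $X^{**}/X$. We call any operator obtained in this way a {\em residue} of $X$. Passing to an equivalent norm on $X$ does not change the set of residues, and it replaces the norm of $X^{**}/X$ by an equivalent one.

\begin{lemma} \label{res}
Let $X$ be a Banach space.
\begin{itemize}
\item[(1)] If $X$ has the $\lambda$-BAP then it has a residue of norm at most $\lambda$.
\item[(2)] If $X$ has the CBAP then it has an idempotent residue.
\item[(3)] If $R$ is reflexive, and $(X \oplus R)^{**}/(X \oplus R)$ is identified with $X^{**}/X$, then every residue of $X \oplus R$ is a residue of $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (1) follows from the weak* lower semicontinuity of the norm.

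(2) \ Let $(T_\alpha)$ be a commuting approximating net. We may assume that $T_\alpha^{**} \to \Phi$. For fixed $\alpha$ we have $T_\alpha T_\gamma = T_\gamma T_\alpha \to T_\alpha$ in norm, with $\gamma$. Since $T_\alpha^{**}$ is weak* continuous, $T_\alpha^{**} \Phi = T_\alpha^{**}$. Taking the limit over $\alpha$ gives $\Phi^2 = \Phi$.

(3) \ Let $j : X \to X \oplus R$ and $P : X \oplus R \to X$ be the canonical maps. Their biduals induce the identification in question and its inverse. If $(T_\alpha)$ is an approximating net for $X \oplus R$ with $T_\alpha^{**} \to \Phi$, then $(P T_\alpha j)$ is one for $X$, and $(P T_\alpha j)^{**} \to P^{**} \Phi j^{**}$.
\end{proof}

The following variant of Johnson's renorming \cite{J3} will give our upper estimates. The norm $p$ in it need not be a dual norm.

\begin{lemma} \label{renorm}
Let $(T_n)$ be an approximating sequence for $X$, and let $K \geq 1$. Suppose that $p$ is an equivalent norm on $X^*$ with $\limsup_n p(T_n^* y) \leq K p(y)$ for all $y \in X^*$. Then $\beta(X) \leq K$.
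\end{lemma}

\begin{proof}
Fix $K < K_1 < L$. If $P$ is a finite rank projection then $T_m + (1-T_m)P$ fixes the range of $P$, and $\Vert (1-T_m)P \Vert \to 0$. So after passing to a subsequence and making perturbations whose norms tend to $0$, we may assume that $T_m T_n = T_n$ for $m > n$. This does not affect the hypothesis. Since the unit sphere of each $T_n^*(X^*)$ is compact, by passing to a further subsequence we may also assume that
$$p(T_m^* y) \leq K_1 \, p(y), \qquad y \in T_n^*(X^*), \; m > n .$$
For a finite set $a = \{ n_1 < \cdots < n_k \}$ put $T_a = T_{n_1} \cdots T_{n_k}$, with $T_\emptyset = 1$. Applying the last inequality repeatedly to $T_a^* = T_{n_k}^* \cdots T_{n_1}^*$, we get a constant $C$ with $\Vert T_a \Vert \leq C K_1^{|a|}$ for all $a$. Therefore
$$|||x||| = \sup_a \, L^{-|a|} \, \Vert T_a x \Vert$$
is a norm with $\Vert x \Vert \leq |||x||| \leq C \Vert x \Vert$.

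If $n \notin a$ then $T_a T_n = T_b$, where $b = \{ m \in a : m < n \} \cup \{ n \}$. Since $|b| \leq |a| + 1$, we have $L^{-|a|} \Vert T_a T_n x \Vert \leq L \, |||x|||$. For the $|a|$ remaining values of $n$ we have
$$L^{-|a|} \Vert T_a T_n x \Vert \leq C (K_1/L)^{|a|} \, \Vert T_n \Vert \, |||x||| .$$
As $\sup_k k (K_1/L)^k < \infty$, there is a constant $C'$ such that the averages $\frac{1}{m} \sum_{n=1}^m T_n$ have norm at most $L + C'/m$ on $(X, |||\cdot|||)$. They converge strongly to $1$. Multiplying them by $L/(L + C'/m)$, we see that this space has the $L$-BAP.
\end{proof}

\section{Incomparable subspaces}

Our building blocks are subspaces of the space of Gowers and Maurey. We need only the following properties of it, for which see \cite[Sections 3 and 4]{GM}. (Ferenczi \cite{Fer} later showed that (iii) holds in every complex hereditarily indecomposable space.)

\begin{theorem} \label{gm} {\rm (Gowers--Maurey)} \
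Over either field there is a reflexive Banach space $G$, with a normalized basis $(e_n)$, such that:
\begin{itemize}
\item[(i)] $\Vert \sum_{n \in u} \pm e_n \Vert \geq |u| / \log_2(|u|+1)$ for all finite nonempty $u \subset \N$ and all signs.
\item[(ii)] $G$ contains no unconditional basic sequence.
\item[(iii)] Every operator $T$ from an infinite dimensional subspace of $G$ into $G$ is the sum of a scalar multiple of the inclusion map and a strictly singular operator.
\end{itemize}
\end{theorem}

The scalar in (iii) is unique, and we denote it by $\tau(T)$. It is linear in $T$, and multiplicative under composition of operators between subspaces of $G$. For infinite dimensional subspaces $Y, Y'$ of $G$ we write $Y \preceq Y'$ if there is an operator $T : Y \to Y'$ with $\tau(T) \neq 0$. Equivalently, there is an upper semi-Fredholm operator from $Y$ to $Y'$. This relation is transitive, it holds if $Y \subset Y'$, and it is unaffected by passing to finite codimensional subspaces. If $Y'$ is an infinite codimensional subspace of $Y$ then $Y \not\preceq Y'$, since an operator $T$ on $Y$ with $\tau(T) \neq 0$ is Fredholm. We say that $Y$ and $Y'$ are {\em incomparable} if $Y \not\preceq Y'$ and $Y' \not\preceq Y$. This means that all operators between them, in either direction, are strictly singular.

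We will produce incomparable subspaces by a category argument on subsequences of the basis, a method familiar from Rosendal's work \cite{Ros}. Let $\mathcal P$ be the set of infinite subsets of $\N$, a comeager subset of $\{0,1\}^{\N}$. For $u \in \mathcal P$ let $G_u$ be the closed span of $\{ e_n : n \in u \}$. We use the following standard fact.
\begin{itemize}
\item[($*$)] If $\mathcal C \subset \mathcal P$ is comeager, then there are finite intervals $I_1 < I_2 < \cdots$ with $w = \N \setminus \bigcup_k I_k$ infinite, and sets $s_k \subset I_k$, such that $\mathcal C$ contains every $u$ with $u \cap I_k = s_k$ for infinitely many $k$.
\end{itemize}
Indeed $\mathcal C$ contains the intersection of a decreasing sequence of dense open sets $O_k$. Having chosen $I_{k-1}$, leave a gap. By treating in turn the finitely many possibilities for the coordinates up to the end of the gap, one finds a pattern $s_k$ on a following interval $I_k$ which forces membership in $O_k$. Note that for each infinite $J \subset \N$, both $u_J = \bigcup_{k \in J} s_k$ and $u_J \cup w$ belong to $\mathcal C$.

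\begin{lemma} \label{meager}
The set $\mathcal R = \{ (u,v) \in \mathcal P \times \mathcal P : G_u \preceq G_v \}$ is meager.
\end{lemma}

\begin{proof}
An upper semi-Fredholm operator on $G_u$ is injective, hence bounded below, on the span of some tail of the basis. So $(u,v) \in \mathcal R$ iff there are $k \in \N$ and a sequence $(y_n)$ in $G_v$ with
$$k^{-1} \Big\Vert \sum_n c_n e_n \Big\Vert \leq \Big\Vert \sum_n c_n y_n \Big\Vert \leq k \Big\Vert \sum_n c_n e_n \Big\Vert$$
for all scalar sequences $(c_n)$ with finite support in $u \setminus [1,k]$. For fixed $k$ these are closed conditions on $(u,v,(y_n))$. Thus $\mathcal R$ is analytic, and so has the Baire property. It is invariant under finite changes of $u$ and $v$, so by the topological zero--one law \cite[8.47]{Kec} it is meager or comeager.

Suppose that it is comeager. Then so is its intersection with its reflection in the diagonal. By the Kuratowski--Ulam theorem \cite[8.41]{Kec} there is a $v$ such that $\mathcal C = \{ u : G_u \preceq G_v \preceq G_u \}$ is comeager. By ($*$) there are disjoint infinite sets $u, w$ with $u$ and $u \cup w$ in $\mathcal C$. Then $G_{u \cup w} \preceq G_u$. This is impossible, since $G_u$ has infinite codimension in $G_{u \cup w}$.
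\end{proof}

We need two classical facts about the approximation property. By a theorem of Szankowski (\cite{Sza}, \cite[Theorem 1.g.6]{LT2}), a Banach space which is not of type $p$ for some $p < 2$ has a subspace failing the approximation property. By Grothendieck's criterion \cite[Theorem 1.e.4]{LT1}, a space $Y$ fails that property iff there are $f_n \in Y^*$ and $y_n \in Y$ with
\begin{equation} \label{trace}
\sum_n \Vert f_n \Vert \Vert y_n \Vert < \infty, \qquad \sum_n f_n(y_n) \neq 0, \qquad \sum_n f_n(y) y_n = 0 \quad (y \in Y).
\end{equation}

\begin{proposition} \label{blocks}
There are pairwise incomparable subspaces $W, Y_1, Y_2, \ldots$ of $G$ such that $W$ fails the approximation property, each $Y_i$ has a basis, and $W \cap Y_1 \cap \cdots \cap Y_i$ is infinite dimensional for every $i$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the set of $u \in \mathcal P$ such that $G_u$ and $G_v$ are incomparable for comeager many $v$. It is comeager, by Lemma \ref{meager} and the Kuratowski--Ulam theorem. Choose $I_k, s_k$ and $w$ for $\mathcal C$ as in ($*$). By Theorem \ref{gm} (i), $G_w$ has no type $p > 1$, so it has a subspace $W_0$ failing the approximation property. Choose $f_n$ and nonzero $y_n$ satisfying (\ref{trace}) for $W_0$, and extend each $f_n$ to $G$ with the same norm.

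Let $P_k$ be the basis projection of $G$ corresponding to the interval $I_k$. These projections are uniformly bounded, and $\Vert P_k^* f \Vert \to 0$ for every $f \in G^*$, since a basis of a reflexive space is shrinking. By dominated convergence, $\sum_n \Vert P_k^* f_n \Vert \Vert y_n \Vert \to 0$ as $k \to \infty$. Choose an infinite set $J$ over which these numbers are summable, and put
$$g_n = f_n - \sum_{k \in J} P_k^* f_n , \qquad W = \overline{W_0 + G_{u_J}} .$$
Then $\sum_n \Vert g_n \Vert \Vert y_n \Vert < \infty$. Also $g_n = f_n$ on $G_w$, and $g_n = 0$ on $G_{u_J}$. Hence the $g_n$ and $y_n$ satisfy (\ref{trace}) for $W$, so that $W$ fails the approximation property. Moreover
$$G_{u_J} \subset W \subset G_{u_J \cup w}, \qquad u_J, \; u_J \cup w \in \mathcal C .$$

Now choose $v_1, v_2, \ldots \in \mathcal C$ inductively so that $G_{v_i}$ is incomparable with $G_{u_J}$, with $G_{u_J \cup w}$, and with $G_{v_l}$ for $l < i$, and so that $u_J \cap v_1 \cap \cdots \cap v_i$ is infinite. At each stage these are finitely many comeager conditions. Put $Y_i = G_{v_i}$. If $W \preceq Y_i$ then $G_{u_J} \preceq Y_i$, and if $Y_i \preceq W$ then $Y_i \preceq G_{u_J \cup w}$. Both have been excluded.
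\end{proof}

\section{A reflexive space whose operators have symbols}

Modulo strictly singular operators, an operator on a finite direct sum of subspaces of $G$ is a scalar matrix (compare \cite{Fer2}). Incomparability makes most of the off-diagonal entries vanish. We choose the norm on the direct sum so that what remains must be the restriction of a function in a given symbol algebra, with control of its norm.

\begin{theorem} \label{symbol}
Let $\cS$ be a symbol algebra. There exist a separable reflexive space $V$, a subspace $U$ of $V$, an operator $M \in B(V)$, and a contractive unital homomorphism $\Gamma : B(V) \to \cS$, such that:
\begin{itemize}
\item[(i)] $\Gamma(M) = \zeta$, and $\Vert M^k \Vert \leq \Vert \zeta^k \Vert$ for all $k$.
\item[(ii)] $(1-M)V \subset U$ and $MU \subset U$, and $M_{|U}$ is boundedly approximable as an operator on $U$.
\item[(iii)] If $T \in B(V)$ is boundedly approximable then $\Gamma(T)(0) = \Gamma(T)(1) = 0$.
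\item[(iv)] If $T \in B(V)$ and $TV \subset U$ then $\Gamma(T)(1) = 0$.
\end{itemize}
\end{theorem}

\begin{proof}
{\em The spaces.} Let $(\Omega_n)$ be an increasing sequence of finite sets, each containing $0$ and $1$, with union $\mathbb Q \cap [0,1]$. Since $\cS$ contains the polynomials, every scalar function on $\Omega_n$ is the restriction of a member of $\cS$. Write $\Vert \cdot \Vert_n$ for the quotient norm on these functions. It is an algebra norm with $\Vert 1 \Vert_n = 1$. For $F : \Omega_n \to G$ define
$$\Vert F \Vert = \sup \{ \Vert g^* \circ F \Vert_n : g^* \in \Ball(G^*) \} .$$
For fixed $n$ this is equivalent to $\max_t \Vert F(t) \Vert$. If $F(t) = f(t) y$, for a scalar function $f$ and $y \in G$, then $\Vert F \Vert = \Vert f \Vert_n \Vert y \Vert$.

Take the subspaces from Proposition \ref{blocks}. Put $Y_{n,0} = Y_{n,1} = W$ for all $n$. To the pairs $(n,t)$ with $t \in \Omega_n \setminus \{0,1\}$ assign spaces $Y_{n,t}$ from the sequence $(Y_i)$, different pairs receiving different spaces. Define
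$$V_n = \{ F : \Omega_n \to G \; : \; F(t) \in Y_{n,t} \text{ for all } t \in \Omega_n \} ,$$
and let $V$ be the $\ell^2$-sum of the $V_n$. This is separable and reflexive. Let
$$U = \{ (F_n) \in V : F_n(1) = 0 \text{ for all } n \}, \qquad M(F_n) = (\zeta F_n) .$$
We write $\Pi_m$ for the projection of $V$ onto its first $m$ summands, and $j_{n,t} : Y_{n,t} \to V$ and $\delta_{n,t} : V \to Y_{n,t}$ for the coordinate inclusions and evaluations.

It is clear that $\Vert M^k \Vert \leq \Vert \zeta^k \Vert$, and that the two inclusions in (ii) hold. The operator $\Pi_m M_{|U}$ maps into the subspace of $U$ consisting of those $(F_n)$ with $F_n = 0$ for $n > m$ and $F_n(0) = F_n(1) = 0$ for $n \leq m$. This subspace is isomorphic to a finite direct sum of spaces with bases. So $\Pi_m M_{|U}$ is the strong limit of a sequence of finite rank operators on $U$. Since $\Pi_m \to 1$ strongly, Lemma \ref{groth} completes the proof of (ii).

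\smallskip

{\em The symbol map.} For $T \in B(V)$ and $s,t \in \Omega_n$ let $T^n_{ts} = \delta_{n,t} T j_{n,s}$, an operator from $Y_{n,s}$ to $Y_{n,t}$. By incomparability, $\tau(T^n_{ts}) = 0$ unless $s = t$ or $\{s,t\} = \{0,1\}$. Put
$$\Gamma_n(T)(t) = \sum_{s \in \Omega_n} \tau(T^n_{ts}), \qquad t \in \Omega_n .$$
We claim that $\Vert \Gamma_n(T) \Vert_n \leq \Vert T \Vert$. The space $D = \bigcap_{t \in \Omega_n} Y_{n,t}$ is infinite dimensional. For $y \in D$ let $c(y) = \sum_s j_{n,s} y$. This is the constant function in $V_n$ with value $y$, and has norm $\Vert y \Vert$. Consider the operator
$$y \mapsto (T c(y))_n - \Gamma_n(T)(\cdot) \, y$$
from $D$ to the $G$-valued functions on $\Omega_n$. Each of its finitely many coordinates is strictly singular, so it is strictly singular. Given $\epsilon > 0$, there is therefore a unit vector $y \in D$ whose image has norm less than $\epsilon$. Then
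$$\Vert \Gamma_n(T) \Vert_n = \Vert \Gamma_n(T)(\cdot) \, y \Vert \leq \Vert T c(y) \Vert + \epsilon \leq \Vert T \Vert + \epsilon ,$$
which proves the claim.

Since $\Ball(\cS)$ is compact in $C[0,1]$, we can extend $\Gamma_n(T)$ to a function $f_n \in \cS$ of norm at most $\Vert T \Vert$. Fix a free ultrafilter on $\N$, and let $\Gamma(T)$ be the uniform limit of $(f_n)$ along it. Then $\Gamma(T) \in \cS$ and $\Vert \Gamma(T) \Vert \leq \Vert T \Vert$. At a rational point $t$ the value $\Gamma(T)(t)$ is the limit of $\Gamma_n(T)(t)$ along the ultrafilter. Hence $\Gamma(T)$ does not depend on the extensions chosen, $\Gamma$ is linear, $\Gamma(1) = 1$, and $\Gamma(M) = \zeta$.

\smallskip

{\em Multiplicativity.} Fix $n$ and $t \in \Omega_n \setminus \{0,1\}$, and write $j = j_{n,t}$ and $\delta = \delta_{n,t}$. Then $\Gamma_n(T)(t) = \tau(\delta T j)$. We show that
$$L = (1 - j \delta) T j : Y_{n,t} \to V$$
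is strictly singular. We have $\delta L = 0$, and all other coordinates $\delta_{m,s} L$ are strictly singular by incomparability. So $\Pi_m L$ is strictly singular for every $m$. If $L$ were bounded below on an infinite dimensional subspace $Y$, then $L(Y)$ would contain unit vectors $v_m$ with $\Vert \Pi_m v_m \Vert \to 0$. A subsequence of these would be a small perturbation of a normalized block sequence in the $\ell^2$-sum $V$, and so would be equivalent to the unit vector basis of $\ell^2$. Then $\ell^2$ would embed in $Y$, contrary to Theorem \ref{gm} (ii).

For $S, T \in B(V)$ we now have $\delta S T j = (\delta S j)(\delta T j) + \delta S L$, with the last term strictly singular. So $\Gamma_n(ST)(t) = \Gamma_n(S)(t) \, \Gamma_n(T)(t)$. It follows that $\Gamma(ST) = \Gamma(S) \Gamma(T)$ at the rational points of $(0,1)$, and hence everywhere by continuity.

\smallskip

{\em The end points.} Let $T$ be boundedly approximable, and let $s,t \in \{0,1\}$. Then $T^n_{ts}$ is a boundedly approximable operator on $W$. If $\tau(T^n_{ts}) \neq 0$ then it is Fredholm, hence invertible modulo finite rank operators. This would make the identity of $W$ boundedly approximable, which it is not. So $\Gamma_n(T)(0) = \Gamma_n(T)(1) = 0$ for all $n$, giving (iii). Finally, if $TV \subset U$ then $\delta_{n,1} T = 0$ for all $n$, which gives (iv).
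\end{proof}

\section{Spaces with prescribed residues}

Throughout this section $\cS$ is a symbol algebra, and $V, U, M, \Gamma$ are as in Theorem \ref{symbol}. We use the following result of Lindenstrauss \cite{Lin}, which builds on work of James (see also \cite[Theorem 1.d.3]{LT1} and its proof).

\begin{theorem} {\rm (Lindenstrauss)} \
Every separable Banach space is isomorphic to $Z^{**}/Z$ for some Banach space $Z$ such that $Z^{**}$ has a basis.
\end{theorem}

Choose such a $Z$ for $V$, and a surjective operator $q : Z^{**} \to V$ with kernel $Z$. The space we want is
$$X = X_{\cS} = \{ z \in Z^{**} : qz \in U \} .$$

\begin{lemma} \label{bidual}
There are isomorphisms $X^* \cong Z^* \oplus U^*$ and $X^{**} \cong Z^{**} \oplus U$, respecting the natural dualities, under which $x \in X$ corresponds to $(x, qx)$. The operator
$$Q : X^{**} \to V, \qquad Q(z,u) = u - qz ,$$
is surjective and has kernel $X$.
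\end{lemma}

\begin{proof}
Define $\Lambda : Z^* \oplus U^* \to X^*$ by $\Lambda(z^*,u^*)(x) = x(z^*) + u^*(qx)$. Write $\Lambda^* = (\rho, \sigma) : X^{**} \to Z^{**} \oplus U$, so that $\Lambda^* x = (x,qx)$ for $x \in X$. Here $\sigma$ is the bidual of the surjection $q_{|X} : X \to U$, whose kernel is $Z$. So $\sigma$ is surjective with kernel $i^{**}(Z^{**})$, where $i : Z \to X$ is the inclusion. The operator $\rho \, i^{**}$ on $Z^{**}$ is weak* continuous and fixes $Z$ pointwise, so it is the identity. Thus $\rho$ maps $\ker \sigma$ bijectively onto $Z^{**}$. It follows that $\Lambda^*$, and hence $\Lambda$, is an isomorphism. The assertions about $Q$ are now immediate.
\end{proof}

We make these identifications from now on, and we use $Q$ to identify $X^{**}/X$ with $V$. In particular $X^{**}$ is separable, and every residue of $X$ has a symbol.

\begin{proposition} \label{upper}
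The space $X$ has the BAP, and $\beta(X) \leq r(\zeta)$.
\end{proposition}

\begin{proof}
Let $N = M_{|U} \in B(U)$. By Theorem \ref{symbol} (ii) we may define an operator on $X^{**} = Z^{**} \oplus U$ by
$$\Phi_0(z,u) = (z, \, (1-M) q z + N u) .$$
It fixes each element $(x,qx)$ of $X$. It is the sum of $0 \oplus N$ and an operator which factors through $Z^{**}$, so it is boundedly approximable. By local reflexivity there is a bounded net $(T_\alpha)$ of finite rank operators on $X$ with $T_\alpha^{**} \to \Phi_0$ point-weak*. Let $P$ be the coordinate projection of $X^* = Z^* \oplus U^*$ onto $U^*$. From the formula for $\Phi_0$ we get
\begin{equation} \label{three}
T_\alpha x \to x, \qquad T_\alpha^*(z^*,0) \to (z^*,0), \qquad P T_\alpha^*(0,u^*) \to N^* u^* ,
\end{equation}
weakly in $X$, $X^*$ and $U^*$ respectively, for all $x \in X$, $z^* \in Z^*$ and $u^* \in U^*$. These spaces are separable. So by Mazur's theorem there is a sequence $(T_n)$ of convex combinations of the $T_\alpha$ for which all three limits in (\ref{three}) hold in norm. In particular $(T_n)$ is an approximating sequence, and $X$ has the BAP.

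Let $K > r(\zeta)$. By Theorem \ref{symbol} (i), the formula $|u^*| = \sup_{k \geq 0} K^{-k} \Vert (N^*)^k u^* \Vert$ defines an equivalent norm on $U^*$, and $|N^* u^*| \leq K |u^*|$. Choose $C$ such that the $Z^*$-coordinate of $T_n^*(0,u^*)$ has norm at most $C |u^*|$, for all $n$ and $u^*$. For $\epsilon > 0$ put $p(z^*,u^*) = \epsilon \Vert z^* \Vert + |u^*|$. Then
$$\limsup_n \, p(T_n^*(z^*,u^*)) \leq \epsilon \Vert z^* \Vert + \epsilon C |u^*| + K |u^*| \leq (K + \epsilon C) \, p(z^*,u^*) .$$
By Lemma \ref{renorm} we have $\beta(X) \leq K + \epsilon C$. Now let $\epsilon \to 0$, and then $K \to r(\zeta)$.
\end{proof}

The residue induced by $\Phi_0$ is $M$, whose symbol is $\zeta$. The symbol of any other residue has the same boundary values:

\begin{theorem} \label{ends}
If $\phi \in B(V)$ is a residue of $X$ then $\Gamma(\phi)(0) = 0$ and $\Gamma(\phi)(1) = 1$.
\end{theorem}

\begin{proof}
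Let $(T_\alpha)$ be an approximating net with $T_\alpha^{**} \to \Phi$ point-weak*, where $Q \Phi = \phi Q$. Since $1 - \Phi$ vanishes on $X = \ker Q$, there are operators $S_1 : V \to Z^{**}$ and $S_2 : V \to U$ with
\begin{equation} \label{factor}
(1 - \Phi) \xi = (S_1 Q \xi, \, S_2 Q \xi), \qquad \xi \in X^{**} .
\end{equation}
We regard $S_2$ as an element of $B(V)$. Applying $Q$ to (\ref{factor}) gives $1 - \phi = S_2 - q S_1$. The operator $q S_1$ factors through $Z^{**}$, so it is boundedly approximable. By Theorem \ref{symbol} (iii),
$$1 - \Gamma(\phi)(t) = \Gamma(S_2)(t), \qquad t = 0, 1 .$$
By Theorem \ref{symbol} (iv) we have $\Gamma(S_2)(1) = 0$. So $\Gamma(\phi)(1) = 1$.

For the other end point, recall that the coordinate projection $\sigma : X^{**} \to U$ is weak*-to-weak continuous. If $u \in U$ then $Q(0,u) = u$, and so by (\ref{factor}),
$$u - S_2 u = \sigma \Phi(0,u) = \lim_\alpha \, \sigma T_\alpha^{**}(0,u) \quad \text{weakly} .$$
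Hence the restriction of $1 - S_2$ to $U$ is boundedly approximable. Since $(1-M)V \subset U$, the operator $(1-S_2)(1-M)$ on $V$ is boundedly approximable too. Its symbol $(1 - \Gamma(S_2))(1 - \zeta)$ must therefore vanish at $0$. That is, $\Gamma(S_2)(0) = 1$, and so $\Gamma(\phi)(0) = 0$.
\end{proof}

\begin{corollary} \label{nomap}
Let $R$ be any reflexive space. Then $X \oplus R$ has the MAP in no equivalent norm, and it fails the CBAP.
\end{corollary}

\begin{proof}
Suppose that $X \oplus R$ has the MAP in some equivalent norm, and give $V$ the corresponding quotient norm. Then $\Gamma$ is still a bounded unital homomorphism on $B(V)$. By Lemma \ref{res} (1) and (3) there is a residue $\phi$ of $X$ with $\Vert \phi \Vert \leq 1$, that is, with $1 - \phi \in \FF_{B(V)}$. By Theorem \ref{ends}, $\Gamma(1-\phi)$ vanishes at $1$ but not at $0$. This contradicts Lemma \ref{supp}.

If $X \oplus R$ had the CBAP then $X$ would have an idempotent residue, by Lemma \ref{res} (2) and (3). Its symbol would be a continuous function from $[0,1]$ onto $\{0,1\}$.
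\end{proof}

\section{Renormings and finite dimensional decompositions}

The reflexive summand in Corollary \ref{nomap} lets us pass from the BAP to the $\pi$-property. The device for doing so goes back to Johnson \cite{J2}. We include the short proof.

\begin{lemma} \label{pi}
If $X$ is a separable space with the BAP, then there is an $\ell^2$-sum $R$ of a sequence of finite dimensional spaces such that $X \oplus R$ has the $\pi$-property. Also $\beta(X \oplus R) \leq \beta(X)$.
\end{lemma}

\begin{proof}
Let $(T_n)$ be an approximating sequence, and let $R$ be the $\ell^2$-sum of the spaces $E_n = T_n(X)$. Fix $n$, and write $T_n = ba$, where $a : X \to E_n$ and $b$ is the inclusion of $E_n$ in $X$. Define $J : E_n \to X \oplus E_n$ and $J' : X \oplus E_n \to E_n$ by
$$J y = (by, (1-ab)y), \qquad J'(x,y) = (2 - ab) a x + (1-ab) y .$$
Then $J'J = (2-ab)ab + (1-ab)^2 = 1$. So $JJ'$ is a finite rank projection, with norm bounded independently of $n$, and
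$$JJ'(x,0) = \big( (2-T_n) T_n x, \; a (2-T_n)(1-T_n) x \big) .$$
Let $P_n$ be the projection on $X \oplus R$ which acts as $JJ'$ on $X \oplus E_n$, as the identity on $E_k$ for $k < n$, and as zero on $E_k$ for $k > n$. The sequence $(P_n)$ is bounded, and converges pointwise to the identity on $X$ and on each $E_k$. So it converges strongly to $1$. The last assertion holds because $R$ has the MAP.
\end{proof}

We can now answer (A) and (B).

\begin{theorem} \label{main1}
Over either field there is a Banach space $E$, with $E^{**}$ separable, such that:
\begin{itemize}
\item[(1)] $E$ has the $\pi$-property, and for each $\epsilon > 0$ it has the $(1+\epsilon)$-BAP in some equivalent norm.
\item[(2)] $E$ has the MAP in no equivalent norm.
\item[(3)] $E$ fails the CBAP. In particular it has no finite dimensional decomposition.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\cS$ be the Lipschitz algebra of Example \ref{lip}, and let $E = X_{\cS} \oplus R$ with $R$ as in Lemma \ref{pi}. Since $r(\zeta) = 1$, item (1) follows from that lemma and Proposition \ref{upper}. Since $R$ is separable and reflexive, $E^{**}$ is separable by Lemma \ref{bidual}, and (2) and (3) follow from Corollary \ref{nomap}.
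\end{proof}

{\bf Remark.} In this example the residue $M$ has spectral radius $1$. So no estimate of spectral radii could rule out the MAP. What is used is the uniform bound on the roots of a real positive element.

\begin{theorem} \label{main2}
Over either field, and for every $K > 1$, there is a Banach space $E$ with the $\pi$-property, with $E^{**}$ separable, and with $\beta(E) = K$. Thus there is no constant $\lambda$ such that every separable space with the BAP has the $\lambda$-BAP in some equivalent norm.
\end{theorem}

\begin{proof}
Let $\cS$ be the algebra of Example \ref{hinf}, and let $E = X_{\cS} \oplus R$ with $R$ as in Lemma \ref{pi}. As before, $E$ has the $\pi$-property and separable bidual, and $\beta(E) \leq r(\zeta) = K$.

Suppose that $E$ has the $\lambda$-BAP in some equivalent norm. By Lemma \ref{res} there are a residue $\phi$ of $X_{\cS}$ and a constant $C$ with $\Vert \phi^k \Vert \leq C \lambda^k$ for all $k$, in the original norm of $V$. Let $f = \Gamma(\phi)$. Then $\Vert f \Vert^k = \Vert f^k \Vert \leq C \lambda^k$ for all $k$, so that $|f| \leq \lambda$ on the disk of radius $K$. By Theorem \ref{ends} we have $f(0) = 0$ and $f(1) = 1$. The Schwarz lemma gives $1 = |f(1)| \leq \lambda / K$.
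\end{proof}

\begin{corollary}
There is a complemented subspace of a space with a basis which fails the CBAP, and which is not isomorphic to any space with the MAP.
\end{corollary}

\begin{proof}
Every separable space with the BAP is isomorphic to a complemented subspace of a space with a basis \cite{JRZ,Pel}. Apply this to the space in Theorem \ref{main1}.
\end{proof}

We end by returning to Banach algebras. In \cite[Section 4]{BO} a closed right ideal of $A$ is called a right $\FF$-ideal if it has a left bounded approximate identity in $\FF_A$. An example of Dixon, recalled in \cite[Example 4.1]{BO}, shows that a separable Banach algebra with a left bounded approximate identity need not have a commuting one. This can happen even for an algebra $K(E)$ of compact operators.

\begin{corollary}
Let $E$ be the complex space constructed in Theorem {\rm \ref{main1}}. Then $K(E)$ is separable and has a left bounded approximate identity, but it has no commuting one. It is not a right $\FF$-ideal for any equivalent unital Banach algebra norm on $B(E)$.
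\end{corollary}

\begin{proof}
Any approximating net for $E$ is a left bounded approximate identity for $K(E)$. So the finite rank operators are dense in $K(E)$, which is separable because $E^*$ is. Suppose that $(T_\alpha)$ is a commuting left bounded approximate identity. It converges strongly to $1$, and the proof of Lemma \ref{res} (2) shows that any point-weak* limit point $\Phi$ of $(T_\alpha^{**})$ is idempotent. Approximating the $T_\alpha$ in norm by finite rank operators, we see that $\Phi$ induces a residue of $E$. But we saw in the proof of Corollary \ref{nomap} that $E$ has no idempotent residue.

For the last assertion, by \cite[Corollary 4.5]{BO} and its proof, a separable right $\FF$-ideal in a unital Banach algebra $A$ has a left bounded approximate identity of the form $(z^{1/n})$ with $z \in \FF_A$. The terms of such a sequence commute.
\end{proof}

\end{document}
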